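\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Mg}{\mathcal M_g}
\newcommand{\Mb}{\overline{\mathcal M}_g}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[The total length and the slope]
{The Total Length of Reduction Graphs and the Slope of the Moduli Space of Curves}
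\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inequalities for the tau constant and related invariants of metrized graphs bound the height of a curve from below by a universal multiple of the total length of its reduction graphs. For a general curve of genus $g$, the best multiple is $1/s_g$, where $s_g$ is the slope of the cone of effective divisors on $\Mb$. We prove that
$$\frac{12\pi^2-o(1)}{(\log g)^2}\leq s_g\leq \frac{C}{\log\log g}$$
as $g\to\infty$. In particular, the slope has no positive lower bound independent of the genus, and effective divisors of slope less than $6$ exist in every large genus. As a consequence, the effective Bogomolov bound over function fields improves by an unbounded factor outside a divisor of the moduli space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

The reduction graphs of a curve are metrized graphs, and inequalities between their invariants turn into inequalities between heights. The main difficulty is usually to make the constants independent of the genus. Baker and Rumely \cite{BR} conjectured that the tau constant $\tau(\Gamma)$ is at least a universal multiple of the total length $\ell(\Gamma)$. Cinkir \cite{C1} proved this when the edge connectivity is at least $5$, and Wang \cite{Wa} recently proved it in general. Cinkir \cite{C2} also used his identities for $\tau(\Gamma)$ to settle Zhang's conjectures \cite{Zh2} on metrized graphs.

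Let $X$ be a curve of genus $g\geq 2$ over a complex function field. Let $h(X)$ be its height, $\omega_a^2$ the self-intersection of its admissible dualizing sheaf, and $\ell(X)$ the total length of all its reduction graphs. The work of Zhang and Cinkir gives
\begin{equation}\label{eqn known}
\omega_a^2\geq c\cdot \ell(X),\qquad h(X)\geq \frac{g}{8g+4}\,\ell(X),
\end{equation}
with a universal $c>0$. The first inequality makes the Bogomolov conjecture effective. The second is the slope inequality of Cornalba--Harris \cite{CH} and Xiao \cite{X}.

These inequalities hold for every curve, so their constants must allow for special curves. For instance, the second one is attained by hyperelliptic curves. One may ask whether they have the right order of magnitude for a general curve. The infimum of the numbers $s$ such that $\ell(X)\leq s\cdot h(X)$ holds outside a proper closed subset of the moduli space is the \emph{slope} $s_g$ of Harris and Morrison \cite{HM}. So we are led to the following well-known problem, for which we refer to the survey \cite{CFM}.

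\begin{question}\label{question}
Is there a universal constant $c>0$ such that $s_g\geq c$ for all $g$?
\end{question}

Harris and Morrison conjectured that $s_g\geq 6+\frac{12}{g+1}$. Farkas and Popa \cite{FP} found a counterexample, and Farkas \cite{Fa} found infinitely many. To our knowledge, however, all effective divisors found so far have slope greater than $6$, and the known lower bounds \cite{HM}, \cite{Ch}, \cite{P} are at best of order $1/g$. For the moduli space of abelian varieties, the slope is known to tend to zero by the work of Tai \cite{T}.

In this paper, we answer Question~\ref{question} in the negative, and we replace the lower bounds of order $1/g$ by one of order $1/(\log g)^2$. Namely, we prove in Theorems~\ref{thm lower} and~\ref{thm main} that
\begin{equation}\label{eqn main}
\frac{12}{1+\big(1+\frac1\pi\log(4g-2)\big)^2}\;\leq\; s_g\;\leq\;\frac{C}{\log\log g}.
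\end{equation}
The first inequality holds for all $g\geq2$. The second holds for all large $g$, with a universal $C$. It follows that for a general curve both inequalities in \eqref{eqn known} can be improved by a factor of order $\log\log g$, and that neither can be improved by more than a factor of order $(\log g)^2$ (Theorems~\ref{thm general} and~\ref{thm converse}). The two sides of \eqref{eqn main} do not match, and our divisors of small slope are not explicit.

Both proofs vary one annulus of a Riemann surface at a time, much as \cite{C1} varies one edge of a graph at a time. For the lower bound, we take a point where the norm of a modular form is largest and pinch an annulus around its shortest geodesic. For the upper bound, we modify the Weil--Petersson metric by a function of the lengths of the short geodesics. This gives a metric on a line bundle of small slope, whose curvature is positive unless short geodesics cluster. We show that clusters are so rare in large genus that Demailly's holomorphic Morse inequality produces sections.

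Several ingredients are borrowed. Examining a modular form at the maximum of its norm is classical for Siegel modular forms (see \cite{PY}), and the use of a collar around a shortest geodesic is due to Buser and Sarnak \cite{BS}. McMullen \cite{Mc} modified the Weil--Petersson metric by functions of short lengths for another purpose. Kim, Wan and Zhang \cite{KWZ} proved that the reciprocal of a length function is plurisuperharmonic. Morse integrals were estimated probabilistically by Demailly \cite{D2}. Our counting rests on Mirzakhani's work \cite{M1}, \cite{M2}, and the notion of a tangle is adapted from Monk and Thomas \cite{MT}.

\section{Reduction graphs and the slope}\label{sec background}

In this section, we fix the notation and state the results that we use without proof. Throughout, $g\geq2$ and $N=3g-3$. The letters $C$ and $c$ denote positive universal constants, which may change from one occurrence to the next.

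Let $\Mb$ be the moduli stack of stable complex curves. Let $\lambda$ be the determinant of the Hodge bundle, let $\delta$ be the total boundary divisor, and put $\kappa=12\lambda-\delta$. On the deformation space of a curve with $k$ nodes, $\delta$ has the equation $q_1\cdots q_k=0$, where the $q_i$ are plumbing parameters. The slope is
$$s_g=\inf\Big\{\frac ab \;:\; a,b\in\ZZ_{>0},\ H^0(\Mb,a\lambda-b\delta)\neq0\Big\}.$$
Since the components $\delta_i$ of $\delta$ are effective, this is also the infimum of $a/\min b_i$ over effective divisors of class $a\lambda-\sum b_i\delta_i$ with all $b_i>0$.

\begin{remark}\label{rem cover}
We fix a smooth projective variety $Y$ with a generically finite surjective morphism to $\Mb$. If $s\lambda-\delta$ is pseudoeffective on $Y$, then $s\geq s_g$. Indeed, $\lambda$ is big, so $s'\lambda-\delta$ has an effective multiple on $Y$ for every rational $s'>s$, and this divisor can be pushed forward.
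\end{remark}

Let $B$ be a smooth projective complex curve, and let $X$ be a smooth curve of genus $g$ over $\CC(B)$ with semistable reduction. For $\fp\in B$, let $\Gamma_\fp$ be the dual graph of the fiber of the minimal regular model, with edges of length $1$. The stable model defines a morphism $f:B\to\Mb$, and
$$h(X)=\deg f^*\lambda,\qquad \ell(X)=\sum_\fp\ell(\Gamma_\fp)=\deg f^*\delta .$$
Let $\epsilon(\Gamma_\fp)$ and $\varphi(\Gamma_\fp)$ be Zhang's invariants of these graphs, polarized by the canonical divisor.

\begin{theorem}\cite{Zh1}, \cite{Zh2}, \cite{dJ}\label{thm zhang}
The numbers $\omega_a^2$, $\epsilon(\Gamma_\fp)$ and $\tau(\Gamma_\fp)$ are nonnegative, and
\begin{gather*}
12h(X)=\omega_a^2+\ell(X)+\sum_\fp\epsilon(\Gamma_\fp),\qquad
\omega_a^2\geq\frac{2g-2}{2g+1}\sum_\fp\varphi(\Gamma_\fp),\\
2\epsilon(\Gamma_\fp)=\ell(\Gamma_\fp)+4\varphi(\Gamma_\fp)-12\tau(\Gamma_\fp).
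\end{gather*}
\end{theorem}

From here until \S\ref{sec general}, $X$ denotes a compact Riemann surface of genus $g$. It carries the hyperbolic metric, with area element $dA$, and $\ell_\gamma$ is the length of a closed geodesic $\gamma$. The inner product $\frac i2\int_X\alpha\wedge\overline{\alpha'}$ on holomorphic $1$-forms induces the Hodge metric $\|\cdot\|$ on $\lambda$ over $\Mg$.

\begin{lemma}\cite{Mu}\label{lem hodge}
If $e$ generates $\lambda$ near a curve with $k\geq1$ nodes, then $\log\|e\|=O\big(\log\log(1/|q_1\cdots q_k|)\big)$ near that curve.
\end{lemma}

We write $dd^c=\frac i\pi\partial\bar\partial$, and we identify a real $(1,1)$-form $\frac i\pi\sum a_{jk}\,ds_j\wedge d\bar s_k$ with the Hermitian form $(a_{jk})$. Tangent vectors to $\Mg$ at $X$ are represented by harmonic Beltrami differentials $\mu$. Let $\omega=\omega_{WP}/2\pi^2$, where $\omega_{WP}$ is the Weil--Petersson form. As a Hermitian form, $\omega$ is a universal multiple of $\int_X|\mu|^2dA$. Traces and determinants of Hermitian forms are taken with respect to $\omega$.

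\begin{theorem}\cite{W1}, \cite{W2}\label{thm wolpert}
\begin{enumerate}
\item The bundle $\kappa$ has a continuous metric on $\Mb$ which is smooth on $\Mg$, with Chern form $\omega$ there.
\item Near a curve with $k$ nodes, the geodesics $\gamma_1,\dots,\gamma_k$ that are being pinched satisfy $\pi/\ell_{\gamma_i}=\frac1{2\pi}\log(1/|q_i|)+O(1)$. The lengths of the other simple closed geodesics are bounded away from $0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\cite[Chapter 4]{Bu}\label{thm collar}
Let $\gamma$ be a simple closed geodesic. The points at distance $r<\operatorname{arcsinh}(1/\sinh(\ell_\gamma/2))$ from $\gamma$ form an embedded annulus, called the collar of $\gamma$. The curves at distance $r$ have length $\ell_\gamma\cosh r$, which exceeds $2$ at the boundary of the collar. Disjoint simple closed geodesics have disjoint collars, and those of length less than $1$ are pairwise disjoint. The injectivity radius is at least $c$, except at points of collars where $\ell_\gamma\cosh r<1$.
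\end{theorem}

A \emph{multicurve} is a nonempty set of pairwise disjoint simple closed geodesics. Its dual graph $G$ is connected and has one edge for each geodesic. It has one vertex for each complementary piece, labeled by the genus $g_i$ of that piece. If $n_i$ is the valence of this vertex, then $2g_i-2+n_i\geq1$. Automorphisms of $G$ act on the half-edges and preserve the labels.

Let $V_{g,n}(x_1,\dots,x_n)$ be the Weil--Petersson volume of the moduli space of surfaces with boundary lengths $x_1,\dots,x_n$. Put $V_{g,n}=V_{g,n}(0,\dots,0)$ and $V_g=V_{g,0}$. We write $\EE$ for the mean over $\Mg$ with respect to $\omega^N$.

\begin{theorem}\cite{M1}, \cite[Lemma 3.2]{M2}, \cite{MZ}\label{thm mirzakhani}
\begin{enumerate}
\item If $G$ has $k$ edges, then the mean number of multicurves with dual graph $G$ and all lengths at most $R$ is at most
$$\frac{C^k}{V_g\,|\Aut G|}\int_{[0,R]^k}\prod_i V_{g_i,n_i}(x^{(i)})\;x_1\cdots x_k\,dx,$$
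where $x^{(i)}$ lists the lengths of the boundary curves of the $i$-th piece.
\item For every stable pair $(g',n)$, we have $V_{g',n}(x)\leq e^{(x_1+\dots+x_n)/2}V_{g',n}$. If $n\geq4$, we also have $V_{g',n}\leq V_{g'+1,n-2}$.
\item For fixed $n$, the ratio of $V_{g',n}$ to $(4\pi^2)^{2g'-3+n}(2g'-3+n)!/\sqrt{g'}$ has a positive limit as $g'\to\infty$.
\end{enumerate}
\end{theorem}

The factor $C^k$ in part (1) absorbs the powers of $2$ that depend on orbifold conventions. Part (2) lets us reduce to $n\leq3$ without changing $\chi=2g'-2+n$. So part (3) gives, for all stable pairs,
\begin{equation}\label{eqn volumes}
V_{g',n}\leq C\,\frac{(4\pi^2)^{\chi}(\chi-1)!}{\sqrt\chi},
\end{equation}
and the reverse inequality holds with $c$ in place of $C$ when $n=0$.

For a real $(1,1)$-form $\theta$ on an open subset of $Y$, let $Y(\theta)$ be the set where $\theta$ is nondegenerate and has at most one negative eigenvalue.

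\begin{theorem}\cite{D1}\label{thm demailly}
Let $\theta$ be the Chern form of a smooth metric on a line bundle over $Y$. If $\int_{Y(\theta)}\theta^N>0$, then the bundle is big.
\end{theorem}

\section{Pinching an annulus}\label{sec pinching}

In this section, we prove the lower bound in \eqref{eqn main}. We vary the modulus of one annulus in $X$ until it becomes a node. This is the complex analogue of letting the length of one edge of a graph tend to infinity.

Let $A\subset X$ be an embedded annulus of modulus $M$ with noncontractible core. Identify $A$ with $\{q_0<|\xi|<1\}$, where $q_0=e^{-2\pi M}$, and put $\xi'=q_0/\xi$. Cut $X$ along the core, and complete the two halves of $A$ to the discs $|\xi|<1$ and $|\xi'|<1$. For $|q|<1$, let $X_q$ be obtained by replacing these discs with $\{\xi\xi'=q,\ |\xi|<1,\ |\xi'|<1\}$.

This is a holomorphic family of stable curves with $X_{q_0}=X$, and $\delta$ pulls back to the point $q=0$. Write $q=e^{2\pi iz}$ and $y=\im z$. Then $X_q$ contains an annulus $A_q$ of modulus $y$. Define
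$$\phi(y)=-\frac12\log y-\sum_{n\geq1}\log\big(1-e^{-4\pi ny}\big).$$

\begin{lemma}\label{lem subharmonic}
Let $e$ generate the pullback of $\lambda$ to the disc. Then $\log\|e\|+\phi(y)$ is subharmonic on $0<|q|<1$.
\end{lemma}

\begin{proof}
Choose a symplectic homology basis locally. Let $\alpha_1,\dots,\alpha_g$ be the normalized differentials, and let $\Omega$ be the period matrix. The Gram matrix of the $\alpha_j$ is $\im\Omega$, so $\log\|e\|-\frac12\log\det\im\Omega$ is harmonic. Differentiating twice gives
$$\Delta_z\log\det\im\Omega=-\big\|(\im\Omega)^{-1/2}\,\Omega'\,(\im\Omega)^{-1/2}\big\|^2_{HS},$$
where $\Omega'=d\Omega/dz$ and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.

Identify $A_q$ with $\{|\im\zeta|<y/2\}/\ZZ$. For holomorphic forms on $A_q$, put
$$S(a\,d\zeta,\,a'd\zeta)=\int_0^1a(\zeta)a'(\zeta)\,d\zeta .$$
Rauch's variational formula says that $\Omega'_{jk}=S(\alpha_j,\alpha_k)$. Hence the norm above is the Hilbert--Schmidt norm of the bilinear form $S$ on $H^0(X_q,\Omega^1)$. Restriction to $A_q$ does not increase $L^2$-norms. So this norm is at most the norm of $S$ on all square integrable holomorphic forms on $A_q$.

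That space has the orthogonal basis $e^{2\pi in\zeta}d\zeta$, $n\in\ZZ$. The squared norms are $\sinh(2\pi ny)/(2\pi n)$, read as $y$ when $n=0$. The form $S$ takes the value $1$ on the pairs of indices $(n,-n)$ and vanishes on all other pairs. Therefore
$$\Delta_z\log\|e\|\geq-\frac1{2y^2}-\sum_{n\geq1}\Big(\frac{2\pi n}{\sinh 2\pi ny}\Big)^2=-\phi''(y).\qedhere$$
\end{proof}

\begin{lemma}\label{lem eta}
For all $y>0$, we have $-\phi'(y)\leq\frac\pi6+\frac{\pi}{24y^2}$.
\end{lemma}

\begin{proof}
In terms of Dedekind's function, $\phi(y)=-\frac{\pi y}6-\log\big(\sqrt y\,\eta(2iy)\big)$. The transformation law $\sqrt{2y}\,\eta(2iy)=\eta\big(\frac{i}{2y}\big)$ gives
$$\phi(y)=\frac{\log2}2-\frac{\pi y}6+\frac\pi{24y}-\sum_{n\geq1}\log\big(1-e^{-\pi n/y}\big).$$
Each function $-\log(1-e^{-\pi n/y})$ is increasing, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop lower}
Suppose that every compact Riemann surface of genus $g$ contains an embedded annulus of modulus $M$ with noncontractible core. Then
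$$s_g\geq\frac{12}{1+1/(4M^2)}.$$
\end{proposition}

\begin{proof}
Let $\Phi$ be a nonzero section of $a\lambda-b\delta$ with $a,b>0$. We view it as a section of $a\lambda$ that vanishes to order at least $b$ along $\delta$. By Lemma~\ref{lem hodge}, $\|\Phi\|$ tends to $0$ at the boundary. So $\log\|\Phi\|$ attains its maximum $w$ at some $X\in\Mg$.

Form the family $X_q$ from an annulus of modulus $M$ in $X$. On this family $\Phi=q^b\Phi_0(q)e^a$, with $\Phi_0$ holomorphic in the whole disc. By Lemma~\ref{lem subharmonic}, the function
$$W(q)=\log\|\Phi\|(X_q)+a\phi(y)+2\pi by=\log|\Phi_0(q)|+a\big(\log\|e\|+\phi(y)\big)$$
is subharmonic on the punctured disc. By Lemma~\ref{lem hodge}, it is bounded above by $O(\log y)$ as $q\to0$, so it extends subharmonically to $q=0$. For $0<y<M$, the maximum principle on the disc $|q|\leq e^{-2\pi y}$ gives
$$w+a\phi(M)+2\pi bM=W(q_0)\leq w+a\phi(y)+2\pi by.$$
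Letting $y$ tend to $M$, we obtain $2\pi b\leq-a\phi'(M)$. Now Lemma~\ref{lem eta} gives $b/a\leq\frac1{12}+\frac1{48M^2}$.
\end{proof}

\begin{theorem}\label{thm lower}
For every $g\geq2$,
$$s_g\geq\frac{12}{1+\big(1+\frac1\pi\log(4g-2)\big)^2}.$$
\end{theorem}

\begin{proof}
Let $\gamma$ be a shortest closed geodesic on $X$, of length $l$. Open discs of radius $l/2$ embed in $X$. Comparing areas gives $\cosh(l/2)\leq2g-1$, so $l\leq2\log(4g-2)$.

Let $r$ be the largest width of an embedded tubular neighborhood of $\gamma$. Then there is a geodesic arc of length $2r$ which is perpendicular to $\gamma$ at both ends. Together with an arc of $\gamma$ of length at most $l/2$, it forms a noncontractible loop. Hence $r\geq l/4$.

The neighborhood has modulus $\frac2l\arctan\sinh r$. For $x\geq0$, we have $\arctan\sinh x\geq\arctan x\geq\frac{\pi x}{\pi+2x}$. So the reciprocal of the modulus is at most $2+l/\pi\leq2+\frac2\pi\log(4g-2)$. The result follows from Proposition~\ref{prop lower}.
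\end{proof}

\section{Variation of the modulus}\label{sec variation}

We now turn to the upper bound. In this section, we compute the first two derivatives of $1/\ell_\gamma$ on Teichm\"uller space. We then bound their traces independently of the genus.

Let $\gamma$ be a simple closed geodesic of length $l=\ell_\gamma$. The covering of $X$ that corresponds to $\gamma$ is the annulus
$$A_\gamma=\{\zeta=x+iy:\ 0<y<M\}/\ZZ,\qquad M=M_\gamma=\pi/l,$$
with the hyperbolic metric $l\,|d\zeta|/\sin(ly)$. Let $U_\gamma\subset A_\gamma$ be the set of points at distance less than $1$ from the core $y=M/2$. We lift functions and Beltrami differentials from $X$ to $A_\gamma$ without changing the notation. For $n\neq0$, let $e_n$ be the positive multiple of $e^{2\pi in\zeta}$ that has norm $1$ in $L^2(A_\gamma,dx\,dy)$.

\begin{notation}
We define two Hermitian forms on the tangent space at $X$ by
$$D_\gamma(\mu)=|\partial M_\gamma(\mu)|^2,\qquad H_\gamma(\mu)=-\partial\bar\partial M_\gamma(\mu,\bar\mu).$$
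\end{notation}

\begin{proposition}\label{prop variation}
We have
$$\partial M_\gamma(\mu)=-\int_{A_\gamma}\mu\,dx\,dy,\qquad
H_\gamma(\mu)=2\sum_{n\neq0}\Big|\int_{A_\gamma}\mu\,e_n\,dx\,dy\Big|^2.$$
\end{proposition}

\begin{proof}
For small $s\in\CC$, the Beltrami differentials $\nu=s\mu$ define a holomorphic curve in Teichm\"uller space. Along this curve, $M_\gamma$ is the modulus $M(s)$ of $A_\gamma$ with the complex structure $\nu$. This modulus is the least Dirichlet integral of a real closed form $dx+d\psi$, where $\psi$ is single-valued. With $w=\frac12+\psi_\zeta$, that integral is
$$4\int_{A_\gamma}\frac{|\bar w-\nu w|^2}{1-|\nu|^2}\,dx\,dy .$$
These quadratic forms are uniformly positive and real analytic in $s$, and $\psi=0$ is a minimizer for $s=0$. So the minimizer satisfies $\|\psi_\zeta\|=O(|s|)$, where norms are taken in $L^2(A_\gamma,dx\,dy)$. Expanding, and using $\re\int\psi_\zeta=0$, we find
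\begin{align*}
M(s)&=M-2\re\int\nu+2\|\nu\|^2+\min_\psi\Big(4\|\psi_\zeta\|^2-8\re\int\nu\,\psi_\zeta\Big)+O(|s|^3)\\
&=M-2\re\int\nu+2\|\nu\|^2-4\|\pr_{\mathcal S}\bar\nu\|^2+O(|s|^3).
\end{align*}
Here $\mathcal S$ is the real subspace of $L^2$ formed by the $\psi_\zeta$ with $\psi$ real, and $\pr$ denotes orthogonal projection for the real part of the inner product. This proves the first formula. It also gives
$$\partial_s\partial_{\bar s}M(0)=2\|\mu\|^2-2\|\pr_{\mathcal S}\bar\mu\|^2-2\|\pr_{i\mathcal S}\bar\mu\|^2 .$$

Let $\mathcal S_0\subset\mathcal S$ be the closure of the set of $\psi_\zeta$ with $\psi$ of compact support. Let $\mathcal E$ be the closed complex span of the $e_n$. By Stokes' theorem, $\mathcal S_0$ is orthogonal to $i\mathcal S_0$. The orthogonal complement of their sum is the space $\mathcal E\oplus\CC$ of holomorphic functions in $L^2$. The harmonic functions $\psi$ contribute exactly $\mathcal E\oplus i\RR$ to $\mathcal S$. Thus
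$$\mathcal S=\mathcal S_0\oplus\mathcal E\oplus i\RR,\qquad i\mathcal S=i\mathcal S_0\oplus\mathcal E\oplus\RR .$$
Consequently $\|\pr_{\mathcal S}\bar\mu\|^2+\|\pr_{i\mathcal S}\bar\mu\|^2=\|\mu\|^2+\|\pr_{\mathcal E}\bar\mu\|^2$, which proves the second formula.
\end{proof}

\begin{corollary}\label{cor pointwise}
For a harmonic Beltrami differential $\mu$, we have
\begin{gather*}
0\leq H_\gamma(\mu)\leq C\int_{A_\gamma}|\mu|^2e^{-2\pi\min(y,M-y)}\,dx\,dy,\\
D_\gamma(\mu)\leq\frac C{l^{3}}\int_{U_\gamma}|\mu|^2\,dA .
\end{gather*}
\end{corollary}

\begin{proof}
If $M\leq2$, the first line follows from Bessel's inequality. Suppose that $M>2$ and $n\geq1$, and put $\mu_n(y)=\int_0^1\mu\,e^{2\pi inx}dx$. We have $|e_n|^2=4\pi n\,e^{-4\pi ny}/(1-e^{-4\pi nM})$, so $\int_0^M|e_n|^2e^{2\pi y}dy\leq3$. By the Cauchy--Schwarz inequality,
$$\Big|\int_{A_\gamma}\mu\,e_n\Big|^2\leq3\int_0^M|\mu_n(y)|^2e^{-2\pi y}\,dy .$$
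For $n\leq-1$, the same bound holds with $M-y$ in the exponent. Summing over $n$ proves the first line.

Since $\mu$ is $\sin^2(ly)$ times an antiholomorphic function, its mean over the circle at height $y$ is $\mu_0\sin^2(ly)$ for a constant $\mu_0$. Hence $D_\gamma(\mu)=|\mu_0|^2M^2/4$. On the other hand, $\sin(ly)\geq1/\cosh1$ on $U_\gamma$, so $\int_{U_\gamma}|\mu|^2dA\geq c\,l\,|\mu_0|^2$. This proves the second line.
\end{proof}

Harmonic Beltrami differentials of norm $1$ can be large in the thin part of $X$. We control this by a function $\sigma\geq1$ on $X$. Fix a smooth nondecreasing function $\Psi$ with $\Psi(x)=1$ for $x\leq1$ and $\Psi(x)=x$ for $x\geq2$. On the collar of each simple closed geodesic $\gamma'$ with $\ell_{\gamma'}<1$, put
$$\sigma=\Psi\Big(\frac1{\ell_{\gamma'}\cosh r}\Big),$$
where $r$ is the distance to $\gamma'$. Elsewhere put $\sigma=1$. By Theorem~\ref{thm collar}, $\sigma$ is well defined and smooth.

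\begin{lemma}\label{lem sigma}
In the hyperbolic metric, $|\nabla\log\sigma|\leq C$ and $\Delta\sigma\leq C$. If $\mu_1,\dots,\mu_N$ is an orthonormal basis of harmonic Beltrami differentials, then $\sum_i|\mu_i|^2\leq C\sigma$.
\end{lemma}

\begin{proof}
On a collar, the Laplacian of a function of $r$ is $\partial_r^2+\tanh r\,\partial_r$. Hence $\Delta(1/\cosh r)=-1/\cosh^3r\leq0$. We also have $|\nabla\log\cosh r|\leq1$. The first two claims follow from the chain rule, because $\Psi''$ is supported in $[1,2]$.

The value of $\sum|\mu_i|^2$ at a point $x$ is the maximum of $|\mu(x)|^2$ over all $\mu$ of norm $1$. By the mean value inequality, $|\mu(x)|^2$ is at most $C$ times the integral of $|\mu|^2$ over a disc of radius $1/2$ in the universal cover, centered at a lift of $x$. It remains to see that this disc maps to $X$ with multiplicity at most $C\sigma(x)$.

This is clear where the injectivity radius is at least $c$. At any other point, $x$ lies in a collar and $\ell_{\gamma'}\cosh r<1$. The image of the disc then stays in that collar, and the multiplicity is at most $C/(\ell_{\gamma'}\cosh r)\leq C\sigma(x)$.
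\end{proof}

Put $\sigma_\gamma=1$ if $l<1$, and $\sigma_\gamma=\max_\gamma\sigma$ if $l\geq1$.

\begin{remark}\label{rem sigma}
If $\gamma$ crosses no simple closed geodesic of length less than $1$, then $\sigma_\gamma=1$ by Theorem~\ref{thm collar}. In all cases $\sigma_\gamma\leq e^{Cl}$. Indeed, if $l\geq1$, then $\gamma$ is not contained in the collar of a shorter geodesic. So $\sigma=1$ at some point of $\gamma$, and Lemma~\ref{lem sigma} applies.
\end{remark}

\begin{proposition}\label{prop trace}
We have $\tr H_\gamma\leq C\sigma_\gamma$. If $l\geq1$, then also $\tr D_\gamma\leq C\sigma_\gamma/l^2$.
\end{proposition}

\begin{proof}
If $l\geq1$, then $\sigma\leq C\sigma_\gamma$ on $U_\gamma$, which has area at most $Cl$. So the second claim follows from Corollary~\ref{cor pointwise} and Lemma~\ref{lem sigma}.

Let $\bar\sigma(y)$ be the mean of $\sigma$ over the circle at height $y$ in $A_\gamma$. By the same two results and by symmetry, the first claim follows from
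\begin{equation}\label{eqn mean}
\int_0^{M/2}\bar\sigma(y)\,e^{-2\pi y}\,dy\leq C\sigma_\gamma .
\end{equation}
Put $y_0=1$ if $l<1$, and $y_0=M/2$ if $l\geq1$. In the first case, the circle at height $y_0$ has length $l/\sin l\in(1,2)$. So it lies in the collar of $\gamma$, and $\sigma=1$ on it. In both cases, $\bar\sigma(y_0)\leq\sigma_\gamma$ and $ly_0\leq\pi/2$.

Lemma~\ref{lem sigma} gives $\bar\sigma''(y)\leq C_1l^2/\sin^2(ly)$ with a universal $C_1$. Hence
$$E(y)=\bar\sigma(y)+C_1\log\frac{\sin(ly)}{\sin(ly_0)}$$
is concave on $(0,M)$. We have $E(y_0)\leq\sigma_\gamma$, and $E(y_0\pm y_0/2)\geq-C$ because $\bar\sigma>0$. So $E$ lies below a line through $(y_0,E(y_0))$ whose slope is at most $C\sigma_\gamma/y_0$ in absolute value. For $0<y\leq M/2$, we also have $\sin(ly)/\sin(ly_0)\geq\min(1,y/y_0)$. Therefore
$$\bar\sigma(y)\leq C\sigma_\gamma\Big(1+\frac y{y_0}\Big)+C_1\max\Big(0,\log\frac{y_0}y\Big).$$
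Either $y_0=1$ or $y_0=M/2\leq\pi/2$, and in both cases integration gives \eqref{eqn mean}.
\end{proof}

\section{Systems of short geodesics}\label{sec systems}

In this section, we show that short geodesics are few and that they rarely cluster. We need exponential moments, so we must count multicurves with any number of components, up to $3g-3$.

Let $n_{k,v}(R)$ be the number of multicurves on $X$ whose dual graph has $k$ edges and $v$ vertices, and whose geodesics all have length at most $R$. It vanishes unless $k\leq3g-3$, $v\leq k+1$ and $v\leq2g-2$.

\begin{proposition}\label{prop strata}
For $R\geq1$ and $k,v\geq1$,
$$\EE\,n_{k,v}(R)\leq e^{CRk}\,k^{-k/3}\Big(\frac kg\Big)^{v-1}.$$
\end{proposition}

\begin{proof}
We may assume that $k$ and $v$ satisfy the inequalities above. By Theorem~\ref{thm mirzakhani}, the mean is at most $e^{CRk}\,\Sigma/V_g$, where
$$\Sigma=\sum_G\frac1{|\Aut G|}\prod_{i=1}^vV_{g_i,n_i}.$$
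A graph is obtained by listing its vertices with their half-edges and then pairing the $2k$ half-edges. There are at most $(2k)^k$ pairings. Put $\chi=2g-2$ and $\chi_i=2g_i-2+n_i$. Then
$$\Sigma\leq\frac{(2k)^k}{v!}\sum_{(n_i)}\sum_{(\chi_i)}\prod_{i=1}^v\frac{V_{g_i,n_i}}{n_i!},$$
where $n_i,\chi_i\geq1$, $\sum n_i=2k$ and $\sum\chi_i=\chi$. There are at most $4^k$ sequences $(n_i)$, so it is enough to treat one of them. Since $\prod\chi_i\geq\chi/v$, the bounds \eqref{eqn volumes} show that its contribution to $\Sigma/V_g$ is at most
\begin{equation}\label{eqn contribution}
\frac{C^kk^k}{v!\,(\chi-1)!}\sum_{(\chi_i)}\prod_{i=1}^v\frac{(\chi_i-1)!}{n_i!}.
\end{equation}

Put $m_i=\max(n_i-2,1)$ and $m=\sum m_i$. Write $\chi_i=m_i+d_i$, so that $d_i\geq0$ and $\sum d_i=\chi-m$. Since $(m_i-1)!\leq n_i!$, Vandermonde's identity gives
$$\prod_i\frac{(\chi_i-1)!}{n_i!}\leq\prod_i\binom{m_i-1+d_i}{d_i}d_i!\leq\binom{\chi-v}{\chi-m}\prod_id_i!\,.$$
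For every $d\geq0$, we have $\sum_{i=0}^di!\,(d-i)!\leq3\cdot d!$. By induction on $v$, the sum of $\prod d_i!$ over all $(d_i)$ is at most $3^v(\chi-m)!$. Hence \eqref{eqn contribution} is at most
$$\frac{C^kk^k}{v!\,(m-v)!}\cdot\frac{(\chi-v)!}{(\chi-1)!}.$$

We have $m\leq2k$, so $v!\,(m-v)!\geq2^{-m}m!\geq4^{-k}e^{-k}k^m$. We also have
$$\frac{(\chi-1)!}{(\chi-v)!}\geq\Big(\frac{\chi-1}e\Big)^{v-1}\geq\Big(\frac g{2e}\Big)^{v-1}.$$
So the contribution is at most $C^kk^{k-m}g^{1-v}$. Finally, $m\geq v$ and $m\geq2k-2v$, which together give $m+v\geq4k/3$. Thus $k^{k-m}\leq k^{-k/3}k^v$. Absorbing one factor $k$ into $C^k$ completes the proof.
\end{proof}

Fix $L\geq4$. We call a simple closed geodesic \emph{short} if its length is at most $L$. A short geodesic $\gamma$ is \emph{isolated} if $U_\gamma\to X$ is injective and every other short geodesic is at distance more than $2$ from $\gamma$.

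A \emph{tangle} is a union $\gamma\cup a\cup\gamma'$ of total length at most $2L+2$, of the following kind. The curves $\gamma$ and $\gamma'$ are simple closed geodesics, either equal or disjoint. The curve $a$ is a geodesic arc from $\gamma$ to $\gamma'$, whose interior is embedded and disjoint from $\gamma\cup\gamma'$.

\begin{notation}
Let $p=p(X)$ be the number of isolated short geodesics. Let $j=j(X)$ be the largest number of pairwise disjoint tangles. Note that $p\leq3g-3$.
\end{notation}

\begin{lemma}\label{lem tangles}
\begin{enumerate}
\item We have $j\leq2g-2$. If $j\geq1$, then $n_{k,v}(5L)\geq1$ for some $k$ and some $v\geq1+j/2$.
\item The number of short geodesics that are not isolated is at most $e^{CL}j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A regular neighborhood of a tangle has Euler characteristic $-1$. None of its boundary curves bounds a disc in $X$. Otherwise $X$ would be a torus, or would contain a contractible geodesic polygon with at most two corners, or would contain two distinct homotopic closed geodesics. So the neighborhood is isotopic to the interior of a subsurface bounded by closed geodesics, each of length at most $4L+4\leq5L$.

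For $j$ disjoint tangles, these geodesics form a multicurve, and the $j$ subsurfaces are distinct complementary pieces. Thus $j\leq2g-2$ and $v\geq j$. If $j=1$, then $v\geq2$, because $X$ has Euler characteristic at most $-2$. This proves part (1).

Every short geodesic $\gamma$ that is not isolated lies in a tangle. If another short geodesic crosses $\gamma$, let $a$ be an arc of it between consecutive crossings. If a disjoint short geodesic $\gamma'$ is within distance $2$, let $a$ be a shortest arc from $\gamma$ to $\gamma'$. If $U_\gamma$ does not embed, let $a$ be the arc along which a growing tubular neighborhood of $\gamma$ first touches itself.

Now fix $j$ disjoint tangles. None of them is contained in a collar, so by Theorem~\ref{thm collar} each contains a point $x_i$ with injectivity radius at least $c$. Every tangle meets one of the fixed tangles. Hence a short geodesic that is not isolated passes within $4L+4$ of some $x_i$. It is then freely homotopic to a loop at $x_i$ of length at most $9L+8$. Comparing areas in the universal cover shows that there are at most $e^{CL}$ homotopy classes of such loops at $x_i$.
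\end{proof}

\begin{corollary}\label{cor moments}
Let $T\geq1$.
\begin{enumerate}
\item We have $\EE\,p\leq e^{CL}$ and $\EE\,T^p\leq\exp(T^6e^{CL})$.
\item If $T\leq g^{1/20}$, then $\EE\big(T^j\,\one_{j\geq1}\big)\leq g^{-1/15}\exp(e^{CL})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $x\geq1$, we have $(2x)^{6k}/k^k\leq\exp((2x)^6)$. Therefore
\begin{equation}\label{eqn series}
\sum_{k\geq1}x^kk^{-k/6}\leq\exp(Cx^6).
\end{equation}

The isolated short geodesics are pairwise disjoint. So $p\leq\sum_vn_{1,v}(L)$ and $T^p\leq1+\sum_{k,v}T^kn_{k,v}(L)$. Since $k\leq3g$ and $v\leq k+1$, we have $\sum_v(k/g)^{v-1}\leq C^k$. Part (1) now follows from Proposition~\ref{prop strata} and \eqref{eqn series}.

By Lemma~\ref{lem tangles},
$$T^j\,\one_{j\geq1}\leq\sum_k\sum_{v\geq2}T^{2(v-1)}n_{k,v}(5L).$$
For $k\leq3g$, we have $T^2k/g\leq kg^{-9/10}\leq3k^{1/6}g^{-1/15}$. For $1\leq v-1\leq k$, it follows that $(T^2k/g)^{v-1}\leq g^{-1/15}\,3^kk^{k/6}$. So Proposition~\ref{prop strata} bounds the mean by $g^{-1/15}\sum_ke^{CLk}k^{-k/6}$, and \eqref{eqn series} gives part (2).
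\end{proof}

\section{Short geodesics and the slope}\label{sec slope}

In this section, we combine the estimates of \S\ref{sec variation} and \S\ref{sec systems} to prove the upper bound in \eqref{eqn main}. Our metrics are not smooth along the boundary, so we first extend Theorem~\ref{thm demailly} slightly.

\begin{lemma}\label{lem morse}
Let $Z\subset Y$ be a divisor, and let $\mathcal L_1,\mathcal L_2$ be $\QQ$-line bundles on $Y$. Suppose that each $\mathcal L_i$ has a metric with locally bounded weights, which is smooth on $Y-Z$ with semipositive Chern form $\beta_i$ there. Put $\theta=\beta_1-\beta_2$. If $\int_{Y(\theta)}\theta^N>0$, then $\mathcal L_1-\mathcal L_2$ is big.
\end{lemma}

\begin{proof}
The local weights are bounded and plurisubharmonic off $Z$, so they extend plurisubharmonically across $Z$. Write $\beta_i=\theta_i+dd^c\psi_i$, where $\theta_i$ is the Chern form of a smooth metric and $\psi_i$ is bounded. Let $\psi_0\leq0$ be the logarithm of the norm of the section that defines $Z$. Choose a K\"ahler form $\beta_0$ with $\beta_0+\theta_i\geq0$ and $\beta_0+dd^c\psi_0\geq0$.

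For $0<\varepsilon<1$, let $\psi_{i,\varepsilon}$ be a regularized maximum of $\psi_i+\varepsilon\psi_0$ and the constant $-2-\sup|\psi_i|$. We take a regularization that agrees with the maximum when the two arguments differ by at least $1$. Then $\psi_{i,\varepsilon}$ is constant near $Z$, so it is smooth on $Y$. It converges smoothly to $\psi_i$ on compact subsets of $Y-Z$ as $\varepsilon\to0$. The forms $\beta_{i,\varepsilon}=\beta_0+\theta_i+dd^c\psi_{i,\varepsilon}$ are semipositive. Their difference $\theta_\varepsilon=\beta_{1,\varepsilon}-\beta_{2,\varepsilon}$ is the Chern form of a smooth metric on $\mathcal L_1-\mathcal L_2$, and
$$|\theta_\varepsilon^N|\leq(\beta_{1,\varepsilon}+\beta_{2,\varepsilon})^N .$$

The measures on the right converge, locally uniformly off $Z$, to $(2\beta_0+\beta_1+\beta_2)^N$. The potentials are bounded, so by Bedford and Taylor \cite{BT} this limit has the same total mass on $Y-Z$ as each of them has on $Y$. Hence no mass accumulates near $Z$. The function which assigns to a Hermitian form its determinant if it has at most one negative eigenvalue, and $0$ otherwise, is continuous. Therefore $\int_{Y(\theta_\varepsilon)}\theta_\varepsilon^N$ tends to $\int_{Y(\theta)}\theta^N$. Theorem~\ref{thm demailly} applies for small $\varepsilon$.
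\end{proof}

Let $c_1\in(0,1)$ be a small universal constant, to be fixed in the next proof. Given $L\geq4$, choose a rational number $t$ with $c_1L^2/2\leq t\leq c_1L^2$. Choose a smooth function $F$ on $(0,\infty)$ such that
$$F(M)=0\ \text{ for }M\leq\frac\pi L,\qquad F'(M)=2\pi t\ \text{ for }M\geq\frac{2\pi}L,\qquad 0\leq F''\leq CtL .$$
Define
$$u=-\sum_\gamma F(M_\gamma),\qquad\theta=\omega+dd^cu,$$
where $\gamma$ runs over all simple closed geodesics. Only short geodesics contribute. The sum is locally finite on Teichm\"uller space and invariant under the mapping class group, so $u$ is a smooth function on $\Mg$. As Hermitian forms,
$$\theta=\omega+P-Q,\qquad P=\sum_\gamma F'(M_\gamma)H_\gamma,\qquad Q=\sum_\gamma F''(M_\gamma)D_\gamma .$$
Both $P$ and $Q$ are semipositive. Put $J=\theta^N/\omega^N$.

\begin{lemma}\label{lem determinant}
If $c_1$ is small enough, then the following hold.
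\begin{enumerate}
\item We have $\tr(P+Q)\leq CL^2p+e^{CL}j$ and $|J|\leq\exp(CL^2p+e^{CL}j)$.
\item If $j=0$, then $\theta$ is positive definite and $J\geq2^{-p}$.
\item Near a curve with $k$ nodes, $u=t\log|q_1\cdots q_k|+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $0\leq F'\leq CL^2$ and $F''\leq Cc_1L^3$. Moreover, $F''(M_\gamma)=0$ unless $L/2\leq\ell_\gamma\leq L$. By Proposition~\ref{prop trace}, a short geodesic $\gamma$ contributes at most $CL^2\sigma_\gamma$ to $\tr(P+Q)$. By Remark~\ref{rem sigma}, $\sigma_\gamma=1$ if $\gamma$ is isolated, and $\sigma_\gamma\leq e^{CL}$ in general. So Lemma~\ref{lem tangles} gives the bound on the trace. Since $\pm\theta\leq\omega+P+Q$, we also have
$$|J|\leq\det(\omega+P+Q)\leq\exp\tr(P+Q).$$

Suppose that $j=0$. Then every short geodesic is isolated, and the sets $U_\gamma$ embed disjointly in $X$. By Corollary~\ref{cor pointwise},
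$$Q(\mu)\leq Cc_1\sum_{\gamma\text{ short}}\int_{U_\gamma}|\mu|^2dA\leq Cc_1\int_X|\mu|^2dA .$$
We fix $c_1$ so that this gives $Q\leq\omega/2$. Each $D_\gamma$ has rank at most $1$, so $Q$ has rank at most $p$. Since $\theta\geq\omega-Q$, part (2) follows.

By Lemma~\ref{lem tangles}, the number of short geodesics is bounded in terms of $g$ and $L$. Also, $F(M)-2\pi tM$ is constant for large $M$. So part (3) follows from Theorem~\ref{thm wolpert}.
\end{proof}

We are now ready for our main theorem.

\begin{theorem}\label{thm main}
There is a universal constant $C$ such that, for all sufficiently large $g$,
$$s_g\leq\frac C{\log\log g}.$$
In particular, $s_g\to0$ as $g\to\infty$.
\end{theorem}

\begin{proof}
On $\Mg$, give the constant section of $\mathcal O(-t\delta)$ the norm $e^{-u}$. By Lemma~\ref{lem determinant}(3), this metric has locally bounded weights on $\Mb$. Its Chern form on $\Mg$ is $dd^cu$.

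The functions $p$ and $j$ are bounded on $\Mg$. So by Lemma~\ref{lem determinant}(1), there is a positive integer $K$, depending on $g$ and $L$, with $\theta+K\omega\geq0$. We apply Lemma~\ref{lem morse} to the pullbacks to $Y$ of
$$\mathcal L_1=(K+1)\kappa-t\delta,\qquad\mathcal L_2=K\kappa .$$
Here $\kappa$ has the metric of Theorem~\ref{thm wolpert}, and $Z$ is the preimage of the boundary. The two Chern forms are $\theta+K\omega$ and $K\omega$, and their difference is $\theta$. By Lemma~\ref{lem determinant}(2), the class $\kappa-t\delta$ is therefore big on $Y$ provided that
\begin{equation}\label{eqn goal}
\EE\big(J\,\one_{j=0}\big)>\EE\big(|J|\,\one_{j\geq1}\big).
\end{equation}

Take $L=\sqrt{c_2\log\log g}$, where $c_2>0$ is a small universal constant. For large $g$, we have $L\geq4$, and every quantity of the form $\exp(e^{CL})$ is $g^{o(1)}$. By Lemma~\ref{lem determinant}(2), Jensen's inequality and Corollary~\ref{cor moments},
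$$\EE\big(J\,\one_{j=0}\big)\geq2^{-\EE p}-\EE\,\one_{j\geq1}\geq\exp(-e^{CL})-g^{-1/15}\exp(e^{CL}).$$
By Lemma~\ref{lem determinant}(1) and the Cauchy--Schwarz inequality,
$$\EE\big(|J|\,\one_{j\geq1}\big)\leq\big(\EE\,T_1^{\,p}\big)^{1/2}\big(\EE(T_2^{\,j}\,\one_{j\geq1})\big)^{1/2},$$
where $T_1=e^{CL^2}$ and $T_2=\exp(e^{CL})$. For large $g$, we have $T_2\leq g^{1/20}$. So Corollary~\ref{cor moments} gives
$$\EE\big(|J|\,\one_{j\geq1}\big)\leq g^{-1/30}\exp(e^{CL^2}).$$

None of the constants $C$ depends on $c_2$. Choose $c_2$ so that $e^{CL^2}\leq\sqrt{\log g}$ in the last estimate. Then the left side of \eqref{eqn goal} is at least $g^{-o(1)}$, and the right side is at most $g^{-1/30+o(1)}$. Thus \eqref{eqn goal} holds for large $g$.

We conclude that $\kappa-t\delta=12\lambda-(1+t)\delta$ is big on $Y$, with $t\geq\frac12c_1c_2\log\log g$. By Remark~\ref{rem cover}, $s_g\leq12/(1+t)$.
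\end{proof}

\section{General curves}\label{sec general}

In this section, we return to reduction graphs and improve \eqref{eqn known} for general curves. We also treat curves $X$ with semistable reduction over a number field $K$. For these, $h(X)$ is the stable Faltings height defined by the Hodge metric, and
$$\ell(X)=\frac1{[K:\QQ]}\sum_\fp\ell(\Gamma_\fp)\log N\fp .$$

\begin{theorem}\label{thm general}
There is a universal constant $c>0$ with the following property. For every sufficiently large $g$, there are a proper closed subset $Z_g\subset\Mg$ and a real number $b_g$ such that the following hold for each semistable curve $X$ of genus $g$ whose moduli point is not in $Z_g$.
\begin{enumerate}
\item If $X$ is defined over a complex function field, then
$$\omega_a^2\geq h(X)\geq c\,(\log\log g)\,\ell(X).$$
\item If $X$ is defined over a number field, then
$$h(X)\geq c\,(\log\log g)\,\ell(X)-b_g .$$
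\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm main}, there is a nonzero section $\Phi$ of $a\lambda-b\delta$ with $b/a\geq c\log\log g$. By flat base change, we can choose $\Phi$ on the moduli stack of stable curves over $\ZZ$. Let $Z_g$ be its zero locus in $\Mg$.

Over a function field, $f^*\Phi$ is a nonzero section, so $a\,h(X)\geq b\,\ell(X)$. For large $g$, this gives $\ell(X)\leq4h(X)$. Combining it with Theorem~\ref{thm zhang}, we obtain
\begin{align*}
12h(X)&=\omega_a^2+\sum_\fp\Big(2\varphi(\Gamma_\fp)+\frac32\ell(\Gamma_\fp)-6\tau(\Gamma_\fp)\Big)\\
&\leq6\,\omega_a^2+\frac32\ell(X)\leq6\,\omega_a^2+6h(X).
\end{align*}
Hence $h(X)\leq\omega_a^2$, which proves part (1).

Over a number field, we compute the arithmetic degree of $a\lambda$ with the section $\Phi$. This section vanishes to order at least $b\,\ell(\Gamma_\fp)$ at each prime $\fp$. Its norm is bounded on $\Mg$ by Lemma~\ref{lem hodge}. Thus $a\,h(X)\geq b\,\ell(X)-\log\sup\|\Phi\|$, which proves part (2).
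\end{proof}

The factor $\log\log g$ cannot be replaced by anything of larger order than $(\log g)^2$.

\begin{theorem}\label{thm converse}
Let $g\geq2$, and let $Z\subset\Mg$ be a proper closed subset. There is a semistable curve $X$ of genus $g$ over a complex function field, with moduli point not in $Z$, such that
$$\omega_a^2\leq12h(X)<C(\log g)^2\,\ell(X).$$
\end{theorem}

\begin{proof}
Let $0<s<s_g$. By Remark~\ref{rem cover}, $s\lambda-\delta$ is not pseudoeffective on $Y$. By \cite[Theorem 0.2]{BDPP}, it then has negative degree on the members of a family of curves covering $Y$. A general member is not contained in the preimage of $Z$ or of the boundary. Its normalization therefore gives a curve $X$ with $s\,h(X)<\ell(X)$. Take $s=s_g/2$, and apply Theorems~\ref{thm zhang} and~\ref{thm lower}.
\end{proof}

The gap in \eqref{eqn main} appears to come from the proof of Theorem~\ref{thm main}. That proof gives slope $O(1/L^2)$ whenever \eqref{eqn goal} holds, and we were able to check \eqref{eqn goal} only for small $L$. The lower bound is of order $1/L^2$ when $L$ is the largest possible length of a shortest closed geodesic, which is of order $\log g$. This suggests the following replacement for Question~\ref{question}.

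\begin{conjecture}
There is a universal constant $C$ such that $s_g\leq C/(\log g)^2$ for all $g\geq2$.
\end{conjecture}

\begin{thebibliography}{BDPP}

\bibitem[BR]{BR} M. Baker and R. Rumely, Harmonic analysis on metrized graphs, {\em Canad. J. Math.} 59 (2007), 225--275.

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, {\em Acta Math.} 149 (1982), 1--40.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, {\em J. Algebraic Geom.} 22 (2013), 201--248.

\bibitem[Bu]{Bu} P. Buser, {\em Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, Boston, 1992.

\bibitem[BS]{BS} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, {\em Invent. Math.} 117 (1994), 27--56.

\bibitem[Ch]{Ch} D. Chen, Covers of elliptic curves and the moduli space of stable curves, {\em J. reine angew. Math.} 649 (2010), 167--205.

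\bibitem[CFM]{CFM} D. Chen, G. Farkas and I. Morrison, Effective divisors on moduli spaces of curves and abelian varieties, in {\em A Celebration of Algebraic Geometry}, Clay Math. Proc. 18, 2013, 131--169.

\bibitem[C1]{C1} Z. Cinkir, The tau constant and the edge connectivity of a metrized graph, {\em Electron. J. Combin.} 19 (2012), no. 4, P46.

\bibitem[C2]{C2} Z. Cinkir, Zhang's conjecture and the effective Bogomolov conjecture over function fields, {\em Invent. Math.} 183 (2011), 517--562.

\bibitem[CH]{CH} M. Cornalba and J. Harris, Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, {\em Ann. Sci. \'Ecole Norm. Sup.} 21 (1988), 455--475.

\bibitem[D1]{D1} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, {\em Ann. Inst. Fourier} 35 (1985), no. 4, 189--229.

\bibitem[D2]{D2} J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, {\em Pure Appl. Math. Q.} 7 (2011), 1165--1207.

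\bibitem[Fa]{Fa} G. Farkas, Koszul divisors on moduli spaces of curves, {\em Amer. J. Math.} 131 (2009), 819--867.

\bibitem[FP]{FP} G. Farkas and M. Popa, Effective divisors on $\overline{\mathcal M}_g$, curves on $K3$ surfaces, and the slope conjecture, {\em J. Algebraic Geom.} 14 (2005), 241--267.

\bibitem[HM]{HM} J. Harris and I. Morrison, Slopes of effective divisors on the moduli space of stable curves, {\em Invent. Math.} 99 (1990), 321--355.

\bibitem[dJ]{dJ} R. de Jong, N\'eron--Tate heights of cycles on Jacobians, {\em J. Algebraic Geom.} 27 (2018), 339--381.

\bibitem[KWZ]{KWZ} I. Kim, X. Wan and G. Zhang, Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metric, {\em J. Math. Pures Appl.} 141 (2020), 316--341.

\bibitem[Mc]{Mc} C. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic, {\em Ann. of Math.} 151 (2000), 327--357.

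\bibitem[M1]{M1} M. Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, {\em Invent. Math.} 167 (2007), 179--222.

\bibitem[M2]{M2} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, {\em J. Differential Geom.} 94 (2013), 267--300.

\bibitem[MZ]{MZ} M. Mirzakhani and P. Zograf, Towards large genus asymptotics of intersection numbers on moduli spaces of curves, {\em Geom. Funct. Anal.} 25 (2015), 1258--1289.

\bibitem[MT]{MT} L. Monk and J. Thomas, The tangle-free hypothesis on random hyperbolic surfaces, {\em Int. Math. Res. Not.} (2022), 18154--18185.

\bibitem[Mu]{Mu} D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, {\em Invent. Math.} 42 (1977), 239--272.

\bibitem[P]{P} R. Pandharipande, Descendent bounds for effective divisors on $\overline M_g$, {\em J. Algebraic Geom.} 21 (2012), 299--303.

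\bibitem[PY]{PY} C. Poor and D. Yuen, Linear dependence among Siegel modular forms, {\em Math. Ann.} 318 (2000), 205--234.

\bibitem[T]{T} Y.-S. Tai, On the Kodaira dimension of the moduli space of abelian varieties, {\em Invent. Math.} 68 (1982), 425--439.

\bibitem[Wa]{Wa} R. Wang, Uniform positivity of the tau invariant of metrized graphs, preprint, arXiv:2610.04994.

\bibitem[W1]{W1} S. Wolpert, On obtaining a positive line bundle from the Weil--Petersson class, {\em Amer. J. Math.} 107 (1985), 1485--1507.

\bibitem[W2]{W2} S. Wolpert, The hyperbolic metric and the geometry of the universal curve, {\em J. Differential Geom.} 31 (1990), 417--472.

\bibitem[X]{X} G. Xiao, Fibered algebraic surfaces with low slope, {\em Math. Ann.} 276 (1987), 449--466.

\bibitem[Zh1]{Zh1} S. Zhang, Admissible pairing on a curve, {\em Invent. Math.} 112 (1993), 171--193.

\bibitem[Zh2]{Zh2} S. Zhang, Gross--Schoen cycles and dualising sheaves, {\em Invent. Math.} 179 (2010), 1--73.

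\end{thebibliography}

\end{document}
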